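\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[utf8]{inputenc}

\title[Invisible Rough Electric Potentials]{Rough Electric Potentials Can Be Invisible\\ to Near-Field Scattering Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\pair}[1]{\langle#1\rangle}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
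\newcommand{\KK}{\mathcal{K}}
\newcommand{\SL}{\mathcal{S}}
\newcommand{\Rot}{\mathcal{R}}

\begin{document}

\begin{abstract}
We study inverse point-source scattering at a fixed energy in dimension $d\geq3$, where compactly supported potentials in $L^{d/2}$ are known to be determined by their near field. We show that uniqueness fails in weak $L^{d/2}$, and hence in $L^p$ for every $p<d/2$. Any bounded real potential with compact support becomes exactly invisible when a suitable attractive potential of this class is added in a thin shell around it. A second version of this cloak has finite Kato norm, and its scattered waves are bounded and have locally finite energy. We also characterize the data that such potentials produce: the only constraints on the radiating fields are reciprocity and conservation of energy.
\end{abstract}

\maketitle

\section{Introduction}

Fix a dimension $d\geq3$, an energy $\lambda>0$ and radii $0<R_0<R_1$. We write $B_\rho$ and $S_\rho$ for the open ball and the sphere of radius $\rho$ about the origin. Our potentials are real functions $V\in L^1(\Rd)$ with compact support in $B_{R_1}$. Two classes of them will be singled out: those in the weak Lebesgue space $L^{d/2,\infty}$, and those with finite \textit{Kato norm}
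\[ \norm{V}_{\KK}=\sup_{x\in\Rd}\int_{\Rd}\frac{|V(y)|}{|x-y|^{d-2}}\dd y. \]
In both classes, multiplication by $|V|$ is bounded from $H^1$ to $H^{-1}$.

An \textit{incident wave} is a solution $u_{in}$ of $(\Delta+\lambda)u_{in}=0$ in a neighbourhood of $\overline{B_{R_1}}$. The direct problem asks for $u_{sc}\in L^1_{\rm loc}(\Rd)$, with $Vu_{sc}\in L^1(\Rd)$, such that
\begin{equation}\label{eq:S}\tag{S}
\begin{cases}
(\Delta+\lambda-V)\,u_{sc}=Vu_{in}&\text{in }\mathcal{D}'(\Rd),\\
u_{sc}\text{ is radiating}.
\end{cases}
\end{equation}
Radiating refers to the Sommerfeld condition $(\partial_{|x|}-i\lambda^{1/2})u_{sc}=o(|x|^{(1-d)/2})$. The total wave is $u_{to}=u_{in}+u_{sc}$. Let $\Phi_\lambda$ be the radiating solution of $(\Delta+\lambda)\Phi_\lambda=\delta_0$. When $u_{in}=\Phi_\lambda(\cdot-y)$ comes from a point source with $|y|>R_1$, we write $u_{sc}(\cdot,y)$ for the scattered wave. The inverse problem is to recover $V$ from the near-field data $u_{sc}(x,y)$, $|x|,|y|>R_1$.

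For bounded potentials, uniqueness goes back to Sylvester and Uhlmann \cite{SU} and Novikov \cite{No}. In the closely related boundary value problem, Chanillo \cite{Ch} treated $L^p$ with $p>d/2$, and also potentials with small norm in a Fefferman--Phong class containing $L^{d/2,\infty}$. The case of $L^{d/2}$ is due to Lavine and Nachman, see \cite{Na,DKS}. Caro and Garc\'ia \cite{CG} solved the point-source problem, at large energies, for sums of an $L^{d/2}$ potential, which they call \textit{critically singular}, and a $\delta$-shell. Ca\~nizares \cite{Ca} added fractional derivatives of bounded functions, and considered sources and detectors confined to two pieces of hypersurface. Recently, Chen, Jiang, Liu and Tao reached the potentials that arise from $W^{1,d}$ and even $W^{1,2}$ conductivities \cite{CJLT1,CJLT2}.

These works leave open whether the exponent $d/2$ is critical for the inverse problem itself, or only for the methods used to solve it. Our first theorem answers this question.

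\begin{introthm}\label{thm:1}
Let $V_0\in L^\infty(\Rd;\R)$ be supported in $\overline{B_{R_0}}$. There is a real $W\in L^1(\Rd)$, compactly supported in $\{R_0<|x|<R_1\}$ and smooth off a sphere, such that $V=V_0+W$ has the following property. For every incident wave, the problem \eqref{eq:S} has exactly one solution, it satisfies $\norm{Vu_{to}}_{L^1}\leq C\norm{u_{in}}_{L^\infty(B_{R_1})}$, and
\begin{equation}\label{eq:invisible}
u_{sc}(x)=0\qquad\text{for }|x|\geq R_1.
\end{equation}
Moreover, $W$ can be chosen to satisfy either one of the following conditions:
\begin{enumerate}
\item[(a)] $W\leq0$ and $W\in L^{d/2,\infty}$. Given $1\leq p<d/2$, the norm $\norm{W}_{L^p}$ can be made arbitrarily small.
\item[(b)] $\norm{W}_\KK<\infty$, and every scattered wave belongs to $L^\infty(\Rd)\cap H^1_{\rm loc}(\Rd)$.
\end{enumerate}
\end{introthm}

Thus no measurement made outside $B_{R_1}$ at energy $\lambda$ distinguishes $V$ from zero. This includes the scattering amplitude, since plane waves are incident waves. Part (a) shows that $d/2$ is the sharp Lebesgue exponent for uniqueness, and that the smallness in Chanillo's theorem cannot simply be dropped. It also shows that invisible potentials are dense in $L^p(B_{R_1};\R)$ for every $p<d/2$. Part (b) shows that invisibility persists for ordinary finite-energy solutions.

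Zero is only one of the data that can be prescribed. We call a smooth function $A(x,y)$, defined for $|x|,|y|>R_0$, an \textit{admissible kernel} if
\begin{enumerate}
\item[(i)] $A(\cdot,y)$ is a radiating solution of the Helmholtz equation for each $y$;
\item[(ii)] $A(x,y)=A(y,x)$;
\item[(iii)] the functions $u_y=\Phi_\lambda(\cdot-y)+A(\cdot,y)$ satisfy
\[ \int_{S_\rho}\big(\overline{u_y}\,\partial_\nu u_{z}-u_{z}\,\partial_\nu\overline{u_y}\big)\dd S=0\qquad\text{whenever }R_0<\rho<\min(|y|,|z|). \]
\end{enumerate}
Condition (ii) is reciprocity, and (iii) says that the scatterer neither absorbs nor produces energy.

\begin{introthm}\label{thm:2}
Let $A$ be an admissible kernel. Then Theorem \ref{thm:1} holds with \eqref{eq:invisible} replaced by
\begin{equation}\label{eq:data}
u_{sc}(x,y)=A(x,y)\qquad\text{for }|x|,|y|>R_1.
\end{equation}
Conversely, let $A$ be smooth for $|x|,|y|>R_0$. If for every $R_1>R_0$ there is a real potential whose scattered waves lie in $L^\infty\cap H^1_{\rm loc}$ and satisfy \eqref{eq:data}, then $A$ is admissible.
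\end{introthm}

The data depend on $2d-2$ variables and the potential on $d$. For regular potentials the data are therefore heavily constrained; see \cite{HN} for the characterization problem. By Theorem \ref{thm:2}, these constraints disappear for rough potentials. A scalar potential with an arbitrary core $V_0$ can imitate exactly any lossless reciprocal scatterer, such as an obstacle or an anisotropic medium.

We now describe the closest earlier examples. Transparent potentials at fixed energy were found by Sabatier \cite{Sa} and, in the plane, by Grinevich and Novikov \cite{GN}, but they do not have compact support. Greenleaf, Lassas and Uhlmann \cite{GLU} obtained non-uniqueness by means of an impenetrable barrier, which is not integrable. Greenleaf, Kurylev, Lassas and Uhlmann \cite{GKLU} constructed sequences of bounded potentials that cloak approximately; the ideal cloak they approximate is a singular anisotropic medium. Non-uniqueness for bounded measurable conductivities was announced in \cite{OA} and refined in \cite{CJLT2}. Those examples do not yield pairs of integrable potentials. Indeed, if $\Delta\gamma^{1/2}/\gamma^{1/2}$ is integrable for a uniformly elliptic $\gamma$, then $\gamma\in W^{1,2}_{\rm loc}$, where \cite{CJLT2} proves uniqueness. Finally, unique continuation is known to fail below $L^{d/2}$ \cite{KN,KT}. This concerns one solution, whereas invisibility is a condition on all solutions at once.

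We build $W$ from infinitely many layers, which accumulate on a sphere from the inside. Each layer cancels most of the error left by the previous ones. This error is a nonlocal operator, so the main difficulty is to imitate a nonlocal interaction by a local potential while keeping the waves under control.

In section \ref{sect:direct} we construct small radial resonators with a prescribed response. The passage from resonant wells to point interactions, and from many point interactions to a potential, is classical \cite{AGHH,FHT}, as are the multiple scattering equations of Foldy \cite{Fo}. We prove the versions that we need.

Section \ref{sect:ring} contains the central step, proposition \ref{prop:link}. Many resonators of high multipole order are placed on a circle. They carry a collective mode which slowly varying waves can hardly excite. Two weak scatterers couple this mode to the incident wave at two chosen points, and the whole ring then acts as an interaction between those points. Chains of coupled resonators are familiar in optics \cite{YXLS}. The use of two-point interactions as building blocks for nonlocal forms is borrowed from Camar-Eddine and Seppecher \cite{CS}, who realized them by thin conducting fibres. We need, in addition, that a weak interaction be realized with small relative error and at small cost, both measured by powers of its strength.

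These power gains make the iteration of section \ref{sect:layers} converge. Its outcome is a potential with the same data as a given nonlocal $\delta$-shell. Appendix \ref{ap} shows that every admissible kernel comes from such a shell.

\begin{remark}
The potential $W$ depends on $\lambda$ and on $V_0$. The direct problem is shown to be uniquely and stably solvable for all sources outside $B_{R_1}$, which are the ones that define the data. We do not claim a resolvent estimate for arbitrary sources inside the shell, such as those proved for the potentials of \cite{CG,Ca}. Nor do we claim that $-\Delta+V$ is bounded below.
\end{remark}

\section{Direct scattering by small resonators}\label{sect:direct}

In this section and the next, functions are real unless stated otherwise, and we use the real fundamental solution $\Phi=\Re\Phi_\lambda$. For an open set $U$, let $\HH(U)$ be the space of bounded solutions of $(\Delta+\lambda)g=0$ in $U$, with the supremum norm.

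We call $W\in\mathcal{C}^\infty_c(\Rd)$ \textit{regular} if the Fredholm equation $u=g+\Phi*(Wu)$ is uniquely solvable in $L^\infty(\supp W)$. Its \textit{response} to $g$ is then $T_Wg=Wu$. The form $\pair{T_Wg,g'}=\int (T_Wg)\,g'$ is symmetric.

Suppose that $W=\sum_nW_n$ is a finite sum of regular potentials supported in disjoint open sets $U_n$. In terms of $v_n=u-\Phi*(W_nu)$, the equation for $u$ is equivalent to Foldy's system
\begin{equation}\label{eq:foldy}
v_n=g+\sum_{m\neq n}\Phi*(T_{W_m}v_m)\quad\text{in }U_n,
\end{equation}
and $W_nu=T_{W_n}v_n$. In particular, $W$ is regular if \eqref{eq:foldy} is uniquely solvable.

\subsection{Radial resonators}
In this subsection $0<\lambda\leq1$; the result will be applied after rescaling. Let $X$ be the Hilbert space of solutions of the Helmholtz equation in $L^2(B_{1/4})$. Let $j_n$ and $y_n$ be the multiples of $\varrho^{1-d/2}J_{\alpha_n}(\lambda^{1/2}\varrho)$ and $\varrho^{1-d/2}Y_{\alpha_n}(\lambda^{1/2}\varrho)$, where
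\[ \alpha_n=n+\tfrac{d-2}{2}, \]
that are asymptotic to $\varrho^n$ and $\varrho^{2-d-n}$ as $\varrho\to0$. The elements of $X$ of \textit{degree} $n$ are the functions $j_n(|x|)Y(x/|x|)$, with $Y$ a spherical harmonic of degree $n$. Different degrees are orthogonal, and together they span $X$. For a regular $W\in\mathcal{C}_c^\infty(B_{1/4})$, we denote by $\TT_W$ the symmetric operator on $X$ that represents the form $\pair{T_Wg,g'}$.

\begin{lemma}\label{lem:res}
Let $l\geq0$, and let $\Pi$ be the orthogonal projection of $X$ onto degree $l$. There are $C,r_0>0$, depending only on $d$ and $l$, with the following property. For $0<r<r_0$ and $0<|\beta|\leq r^{-1/2}$ there is a radial regular $W\in\mathcal{C}^\infty_c(B_r)$, depending continuously on $\beta$, such that $-Cr^{-2}\leq W\leq0$ and
\begin{equation}\label{eq:res1}
\TT_W=\beta^{-1}\Pi+\TT',\qquad\norm{\TT'}\leq Cr^{2l+d},
\end{equation}
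where $\TT'$ vanishes on the degrees $n\leq l$. Moreover, for $g\in X$ we have the pointwise bound
\begin{equation}\label{eq:res2}
|T_Wg|\leq C\big(\norm{g}+r^{2-d-l}\norm{\beta^{-1}\Pi g}\big)\,|W|.
\end{equation}
\end{lemma}

\begin{proof}
Put $\tau=\log(|x|/r)$. We look for $W=-|x|^{-2}Q(\tau)$ with $Q\in\mathcal{C}_c^\infty(-\infty,0)$ and $0\leq Q<\alpha_{l+1}^2$. If $Y$ has degree $n$, then $|x|^{1-d/2}v(\tau)Y$ solves $(\Delta+\lambda-W)u=0$ precisely when
\begin{equation}\label{eq:ode}
v''=\big(\alpha_n^2-Q-\lambda r^2e^{2\tau}\big)v.
\end{equation}
Let $v_n$ be the solution asymptotic to $e^{\alpha_n\tau}$ at $-\infty$. We call the line spanned by $(v_n(\tau),v_n'(\tau))$ its \textit{phase} at $\tau$. The phases of $v_0,\dots,v_l$ form a point of the torus $(\mathbb{RP}^1)^{l+1}$.

Consider first \eqref{eq:ode} with $\lambda r^2$ replaced by $0$. We claim that the phases at $\tau=0$ can be prescribed. Choose $E\in(\alpha_l^2,\alpha_{l+1}^2)$ so that the numbers $\omega_n=(E-\alpha_n^2)^{1/2}$, $0\leq n\leq l$, are rationally independent. Only countably many $E$ are excluded, because these are linearly independent analytic functions of $E$. For $T>1$, let $Q$ rise from $0$ to $E$ on $[-1,0]$, equal $E$ on $[0,T]$, and return to $0$ on $[T,T+1]$. The two smooth transitions are fixed, and we will translate $Q$ afterwards.

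On $(0,1)$ the functions $v_n$ are sinusoids with distinct frequencies, so their squares are linearly independent. Choose $\chi_0,\dots,\chi_l\in\mathcal{C}_c^\infty(0,1)$ with $\det(\int\chi_iv_n^2)\neq0$, and add $\sum p_i\chi_i$ to $Q$. By the Wronskian identity, the derivative with respect to $p_i$ of the $n$-th phase at $\tau=1$ is $\int\chi_iv_n^2$ times a non-zero factor independent of $i$. Hence a small neighbourhood of $p=0$ is mapped diffeomorphically onto an open subset $O$ of the torus.

Between $\tau=1$ and $\tau=T$ the phases follow, in suitable angular coordinates, the linear flow with frequencies $\omega_n$. Its half-orbits are dense by Kronecker's theorem, so the images of $O$ for $T>1$ cover the torus. The last transition acts by a fixed diffeomorphism. Translating $T+2$ to the origin proves the claim, and the final phases are a local diffeomorphism as functions of $p$.

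We apply this to the phases of $\varrho^n$ for $n<l$ and of $\varrho^{2-d-l}$ for $n=l$. Now restore the term $\lambda r^2e^{2\tau}$ and set
\[ b=-\frac{\norm{j_lY}^2}{2\alpha_l\,\beta},\qquad\text{where }\norm{Y}_{L^2(S_1)}=1. \]
As $r\to0$, the phases at $\varrho=r$ of $j_0,\dots,j_{l-1}$ and of $j_l+b\,y_l$ converge to the ones just prescribed. The convergence is uniform in $\lambda$ and $\beta$, since $|b|^{-1}r^{2l+d-2}\lesssim r^{1/2}$. By the implicit function theorem we can choose $p$, continuously in $\beta$, so that outside $B_r$ the regular solutions of degrees $n<l$ are $j_nY$, and those of degree $l$ are $(j_l+b\,y_l)Y$.

These are the unique solutions of $u=j_nY+\Phi*(Wu)$ in their degrees. Indeed, the addition theorem gives, for $f$ equal to a radial function times a normalized $Y$ and supported in $B_r$,
\[ \Phi*f=-(2\alpha_n)^{-1}\pair{f,j_nY}\,y_nY\quad\text{outside }B_r. \]
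The same formula yields \eqref{eq:res1} on the degrees $n\leq l$. Since $Q$ ranges over a fixed compact family, these solutions are bounded in $B_r$ by $Cr^n$ for $n<l$, and by $C(r^l+|b|r^{2-d-l})$ for $n=l$. This gives \eqref{eq:res2} on those degrees.

Finally, consider functions containing only spherical harmonics of degree greater than $l$. For them Hardy's inequality reads $\int|\nabla u|^2\geq\alpha_{l+1}^2\int|x|^{-2}u^2$. Since $Q<\alpha_{l+1}^2$, the integral equation rescaled to $B_1$ is injective on such functions when $\lambda r^2=0$. It is therefore invertible in $L^\infty(B_1)$ on this subspace, uniformly for small $r$ and for $p$ near its limit. So $W$ is regular, and if $g$ has only degrees greater than $l$, then
\[ \norm{u}_{L^\infty(B_r)}\lesssim\norm{g}_{L^\infty(B_r)}\lesssim r^{l+1}\norm{g}. \]
As $\norm{W}_{L^1}\lesssim r^{d-2}$, this completes the proof of \eqref{eq:res1} and \eqref{eq:res2}.
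\end{proof}

\subsection{Clusters of wells}
A \textit{cluster of size $r$} is a finite sum $\sum_{n\geq1}W_n$ of smooth functions, compactly supported in disjoint balls of radii $r_n=2^{-n}r$, with $-C_dr_n^{-2}\leq W_n\leq0$. Here $C_d$ is the constant of lemma \ref{lem:res} for $l=0$. The next lemma is only needed for part (a) of the theorems.

\begin{lemma}\label{lem:cluster}
Let $W\in\mathcal{C}_c^\infty(U)$ be regular and let $\delta>0$. There are regular clusters $\widetilde W\in\mathcal{C}_c^\infty(U)$ of arbitrarily small size such that, for all $g,g'$ in the unit ball of $\HH(U)$,
\[ |\pair{T_{\widetilde W}g-T_Wg,g'}|\leq\delta,\qquad\norm{T_{\widetilde W}g}_{L^1}\leq C\norm{T_Wg}_{L^1}+\delta, \]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Fix an open set $U'$ with $\supp W\subset U'\subset\subset U$. For small $s>0$, let $z_n$ be the points of $s\mathbb{Z}^d$ where $W\neq0$, and put $c_n=s^dW(z_n)$. Consider the system
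\begin{equation}\label{eq:lattice}
a_n=g(z_n)+\sum_{m\neq n}\Phi(z_n-z_m)\,c_ma_m.
\end{equation}
Let $[x]$ be the lattice point nearest to $x$. Then \eqref{eq:lattice} is the integral equation with kernel $\Phi([x]-[y])W([y])$, taken to be zero if $[x]=[y]$. This kernel is $O(|x-y|^{2-d})$, and it converges to $\Phi(x-y)W(y)$ uniformly away from the diagonal. So the integral operators converge in norm on $L^\infty(U')$.

It follows that \eqref{eq:lattice} is uniquely solvable for small $s$, and that $\max_n|a_n-u(z_n)|\to0$, where $u=g+\Phi*(Wu)$. By equicontinuity, uniformly in $g$ and $g'$,
\[ \sum_nc_na_ng'(z_n)\to\pair{T_Wg,g'},\qquad\sum_n|c_na_n|\to\norm{T_Wg}_{L^1}. \]

Now fix $s$ small. For $l=0$, the form $\pair{\Pi v,v'}$ is a constant multiple of $v(0)v'(0)$. Thus lemma \ref{lem:res}, rescaled to the balls $U_n=B(z_n,s/4)$, provides wells $W_n$ of radii $2^{-n}r$ such that, as $r\to0$,
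\[ \pair{T_{W_n}v,v'}=c_nv(z_n)v'(z_n)+o(1),\qquad\norm{T_{W_n}v}_{L^1}\leq C|c_nv(z_n)|+o(1), \]
uniformly for $v,v'$ in the unit ball of $\HH(U_n)$. The operator in \eqref{eq:foldy} then converges in norm to an operator of finite rank, and the limiting system is equivalent to \eqref{eq:lattice}. Hence $\widetilde W=\sum W_n$ is regular for small $r$, and $v_n(z_n)\to a_n$ uniformly in $g$. Both estimates follow.
\end{proof}

\section{Rings of resonators and two-point interactions}\label{sect:ring}

The goal of this section is to imitate an interaction between two distant points by a local potential.

\begin{prop}\label{prop:link}
Fix $R>0$. There are constants $c\in(0,1)$ and $C,\eps_0>0$ with the following property. Let $\Gamma\subset\Rd$ be a circle with radius in $[R,2R]$, let $x,y\in\Gamma$ and $\theta=\pm1$, and put
\[ \phi(g)=g(x)+\theta g(y). \]
Let $t\in\R$ and $0<\eps<\eps_0$, and let $U$ be an open set containing the $\eps^c$-neighbourhood of $\Gamma$. Then there is a regular $W\in\mathcal{C}_c^\infty(U)$ such that, for all $g,g'$ in the unit ball of $\HH(U)$,
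\begin{gather}
|\pair{T_Wg,g'}-t\,\phi(g)\phi(g')|\leq\eps^c(\eps+|t|),\label{eq:link1}\\
\norm{T_Wg}_{L^1}\leq\eps^c\qquad\text{if }|t|\leq\eps.\label{eq:link2}
\end{gather}
Moreover, $W$ can be chosen to satisfy either one of the following conditions:
\begin{enumerate}
\item[(a)] $W$ is a cluster whose size is smaller than any prescribed positive number.
\item[(b)] If $|t|\leq\eps$, then $\norm{W}_{L^1}\leq\eps^c$, $\norm{W}_\KK\leq C$ and $|T_Wg|\leq C|W|$.
\end{enumerate}
\end{prop}

We call such a $W$ a \textit{link} of strength $t$ and accuracy $\eps$. We first find the collective mode of a ring of resonators, and then couple it to the incident wave.

\subsection{The spectrum of the ring}
Fix the even integer $l=4d+82$, and let $N$ be a large odd integer. Let $L\sim N^{-1}$ be the length of $\Gamma$ divided by $N$, and take $L$ as the unit of length. The circle now has length $N$ and the energy is $\lambda L^2\sim N^{-2}$. We keep the notation $\Phi$ for the rescaled fundamental solution.

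Let $\Rot$ be the rotation by $2\pi/N$ along the circle, and put $x_n=\Rot^nx_0$. We choose coordinates so that $x_0=0$, the unit tangent there is a fixed vector $e$, and the plane of the circle is fixed. Since $d\geq3$, there is a unit vector $e'$ orthogonal to that plane.

Consider the $N$ \textit{ring balls} $B(x_n,1/4)$ and two \textit{port balls} $B(x_n+e',1/4)$, for $n=0$ and $n=n_1\neq0$. We choose $x_0$ and $n_1$ so that the ports lie at bounded distance from the rescaled points $x$ and $y$, respectively. Let $\mathbf{X}$ be the orthogonal sum of the spaces $X$ of these $N+2$ balls. From now on, $\Pi$ is the projection onto degree $l$ in the ring balls, and it vanishes on the ports. Define a symmetric operator on $\mathbf X$ by
\[ (\GG f)_n=\sum_{m\neq n}\Phi*f_m, \]
where $n$ and $m$ run over all the balls and $f_m$ is extended by zero. The balls are uniformly separated, so $\norm{\GG}\lesssim N$.

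\begin{lemma}\label{lem:ring}
For large $N$, the lowest eigenvalue $\sigma_N$ of $\Pi\GG\Pi$ on $\Pi\mathbf{X}$ is simple, and its distance to the other eigenvalues is $\gtrsim N^{-2}$. It converges to a negative number as $N\to\infty$. For a suitable unit eigenvector $\psi$, the restriction $\Psi_N$ of $N^{1/2}\GG\psi$ to the first port converges uniformly to a function $\Psi$ which is not a polynomial. The restriction to the second port is $\Psi_N\circ\Rot^{-n_1}$.
\end{lemma}

\begin{proof}
Let $\mathcal{P}$ be the space of homogeneous harmonic polynomials of degree $l$, with the inner product $P(\partial)\overline{Q}$. To $P\in\mathcal P$ we associate $f_P=j_l(|z|)|z|^{-l}P(z)\in X$. Expanding in spherical harmonics, one finds
\[ \int_{B_{1/4}}f_P\,g=\gamma_N\,P(\partial)g(0)\qquad\text{for all }g\in X, \]
where $\gamma_N$ has a positive limit. So $P\mapsto\gamma_N^{-1/2}f_P$ is an isometry, and we transport it to the other ring balls by $\Rot^n$. As $l$ is even, $\Pi\GG\Pi$ becomes a symmetric block circulant matrix with blocks
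\[ K_n(P,Q)=\gamma_N\big[P(\partial)\,Q_n(\partial)\Phi\big](x_0-x_n),\qquad0<|n|<N/2, \]
where $Q_n$ is the rotated polynomial. We have $\norm{K_n}\lesssim|n|^{2-d-2l}$ uniformly in $N$.

As $N\to\infty$, $\Phi$ tends to a negative multiple of $|z|^{2-d}$. Let $\mathbb{S}$ be the unit sphere of $e^\perp$. Taking the Fourier transform in $e^\perp$ shows that, for $z\cdot e>0$, the function $|z|^{2-d}$ is a positive multiple of
\[ \int_{\mathbb S}\int_0^\infty e^{-\varrho\,z\cdot(e+i\omega)}\varrho^{d-3}\dd\varrho\dd\omega. \]
Consequently, for each fixed $n\neq0$ and with a constant $c_0>0$,
\[ K_n\to-c_0|n|^{2-d-2l}D,\qquad D(P,Q)=\int_{\mathbb S}P(e+i\omega)\,Q(e+i\omega)\dd\omega. \]

We next examine $D$. On the complexification of $\mathcal{P}$ define $JP(\omega)=P(e+i\omega)$, and let $I$ be the antipodal map acting on $L^2(\mathbb S)$. Then $D=J^*IJ$, so $D$ has the same non-zero eigenvalues as $IJJ^*$. Evaluation at $e+i\omega$ is represented by the harmonic polynomial $(z\cdot(e-i\omega))^l/l!$. Hence $IJJ^*$ has the kernel $(1-\omega\cdot\omega')^l/l!$, which is symmetric and positive almost everywhere. By the Perron--Frobenius theorem, $D$ has a simple eigenvalue $a>0$ which is strictly larger than the modulus of every other eigenvalue. Let $P_\infty$ be a corresponding real unit eigenvector.

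The eigenvalues of the circulant matrix are those of the Hermitian matrices
\[ \widehat K(\xi)=\sum_nK_ne^{in\xi},\qquad\xi\in\tfrac{2\pi}{N}\mathbb{Z}\cap[-\pi,\pi]. \]
As a function on $[-\pi,\pi]$, $\widehat K$ converges in $\mathcal C^2$ to $-c_0F(\xi)D$, where
\[ F(\xi)=2\sum_{n\geq1}n^{2-d-2l}\cos n\xi. \]
We have $|F|\leq F(0)$, $F(\xi)<F(0)$ for $\xi\neq0$, and $F''(0)<0$. So the least eigenvalue of the limiting family is $-c_0F(0)a$. It is attained only at $\xi=0$, where it is simple and is a non-degenerate minimum.

For $\xi$ in a fixed neighbourhood of $0$, the lowest eigenvalue of $\widehat K(\xi)$ is therefore simple and uniformly convex in $\xi$. It is even, because $\widehat K(-\xi)=\overline{\widehat K(\xi)}$. Hence it exceeds its value at $0$ by $\gtrsim\xi^2$. All the remaining eigenvalues exceed that value by $\gtrsim1$. This proves the claims on $\sigma_N$.

The eigenvector $\psi$ has all its components equal to $N^{-1/2}P_N$, and we choose the sign so that $P_N\to P_\infty$. It is invariant under $\Rot$, which gives the last claim. By dominated convergence, $\Psi_N$ tends uniformly to a non-zero multiple of
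\[ \sum_{n\in\mathbb{Z}}P_\infty(\partial)|z-ne|^{2-d}. \]
This function is analytic on $\Rd\setminus\mathbb{Z}e$ and unbounded near $0$. So it is not a polynomial on any ball.
\end{proof}

\subsection{Proof of proposition \ref{prop:link}}
Choose the odd integer $N\sim\eps^{-1/(33+d)}$ and set
\[ \eta=N^{-20},\qquad r=N^{-10/l}. \]
Our choice of $l$ gives
\begin{equation}\label{eq:par}
\eps\sim N^{7-d}\eta^2,\qquad r^{2l+d}\leq\eta,\qquad r^{2-d-l}\leq N^{13},\qquad N^{(1-l)/2}\leq\eta^2.
\end{equation}
If $|t|\leq\eps/N$ we take $W=0$. Assume from now on that $|t|>\eps/N$.

\smallskip
\textit{The potential.} As $\Psi$ is not a polynomial, there is a smooth $w$, compactly supported in the first port and independent of $N$, which is orthogonal to all polynomials of degree less than $l$ and satisfies $\int w\Psi=1$. Then $q_N=\int w\Psi_N\to1$.

We place the potential $\eta w$ in the first port and $\theta\eta\,w\circ\Rot^{-n_1}$ in the second. These are regular for large $N$, by a Neumann series. In each ring ball we place the resonator of lemma \ref{lem:res}, with radius $r$ and with a parameter $\beta\in[\sigma_N-N^{-1},\sigma_N+N^{-1}]$ to be chosen below. Let $W$ be the sum of these $N+2$ potentials. The direct sum of their response operators is
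\[ \TT=\beta^{-1}\Pi+\TT_1,\qquad\norm{\TT_1}\lesssim\eta, \]
where $\TT_1$ collects the ports and the operators $\TT'$ of \eqref{eq:res1}.

\smallskip
\textit{The incident waves.} If $c$ is small, the rescaled set $U$ contains the $N^{1/2}$-neighbourhood of the circle. By interior estimates, the derivatives of order $j\leq l$ of $g$ and $g'$ are then $O(N^{-j/2})$ on all the balls. We also write $g\in\mathbf X$ for the family of restrictions of $g$.

By Taylor's formula, the part of $g$ of degree at least $l$ has norm $O(N^{-l/2})$ in each ring ball. On the first port,
\[ \pair{\TT_1g,g'}=\eta\int wgg'+O(\eta^2),\qquad\int wgg'=O(N^{-l/2}), \]
and similarly on the second. With \eqref{eq:par} we obtain
\begin{equation}\label{eq:small}
\norm{\Pi g}\lesssim\eta^2,\qquad\norm{\TT_1g}\lesssim\eta,\qquad|\pair{\TT_1g,g'}|\lesssim\eta^2.
\end{equation}
On the two ports, $g$ equals $g(x)$ and $g(y)$ respectively, up to $O(N^{-1/2})$. So lemma \ref{lem:ring} gives
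\begin{equation}\label{eq:coupling}
\pair{\GG\psi,\TT_1g}=\eta N^{-1/2}\big(q_N\phi(g)+O(N^{-1/2})\big).
\end{equation}

\smallskip
\textit{Reduction to the ring.} Foldy's system is $v=g+\GG\TT v$. Put
\[ \Omega=(1-\GG\TT_1)^{-1},\qquad\MM=\Pi\Omega\GG\Pi,\qquad\zeta=\beta^{-1}\Pi v. \]
The system is equivalent to
\begin{equation}\label{eq:schur}
v=\Omega(g+\GG\zeta),\qquad(\beta-\MM)\zeta=\Pi\Omega g.
\end{equation}
The operators $\Omega\GG$ and $\TT_1\Omega$ are symmetric, and $1+\GG\TT_1\Omega=\Omega$. Hence, if $\beta-\MM$ is invertible on $\Pi\mathbf X$, then $W$ is regular and
\begin{equation}\label{eq:twopot}
\pair{T_Wg,g'}=\pair{\TT v,g'}=\pair{\TT_1\Omega g,g'}+\pair{(\beta-\MM)^{-1}\Pi\Omega g,\Pi\Omega g'}.
\end{equation}
Since $\Omega g=g+\GG\TT_1g+O(N^2\eta^2)$, the bounds \eqref{eq:small} imply
\begin{equation}\label{eq:small2}
|\pair{\TT_1\Omega g,g'}|\lesssim N\eta^2,\qquad\norm{\Pi\Omega g}\lesssim N\eta.
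\end{equation}

Next, $\norm{\MM-\Pi\GG\Pi}\lesssim N^2\eta$. So the lowest eigenvalue $\sigma(\beta)$ of $\MM$ equals $\sigma_N+O(N^2\eta)$, it is simple with a gap $\gtrsim N^{-2}$, and it has a unit eigenvector $\psi'=\psi+O(N^4\eta)$. From \eqref{eq:small}, \eqref{eq:coupling} and \eqref{eq:small2},
\begin{equation}\label{eq:coupling2}
\pair{\psi',\Pi\Omega g}=\pair{\GG\psi,\TT_1g}+O(N^5\eta^2)=\eta N^{-1/2}\big(q_N\phi(g)+O(N^{-1/2})\big).
\end{equation}

\smallskip
\textit{Tuning.} Define
\[ \mu=\frac{L^{d-2}\eta^2q_N^2}{Nt},\qquad\text{so that}\qquad|\mu|\sim N^{-6}\frac{\eps}{|t|}\lesssim N^{-5}. \]
Since $\sigma(\beta)$ is continuous, the intermediate value theorem gives a $\beta$ in our interval with $\beta-\sigma(\beta)=\mu$. For this $\beta$,
\[ (\beta-\MM)^{-1}=\mu^{-1}\psi'\otimes\psi'+O(N^2). \]
We insert this in \eqref{eq:twopot} and use \eqref{eq:small2} and \eqref{eq:coupling2}. Returning to the original unit of length multiplies the form by $L^{d-2}$, and we get
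\[ \pair{T_Wg,g'}=t\,\phi(g)\phi(g')+O\big(N^{-1/2}|t|\big)+O\big(N^{6-d}\eta^2\big). \]
The last term is $O(\eps/N)$. This proves \eqref{eq:link1} for small $c$.

\smallskip
\textit{The cost.} Suppose that $|t|\leq\eps$. Then $|\mu|\gtrsim N^{-6}$, so $\norm{\zeta}\lesssim N^7\eta=N^{-13}$. By \eqref{eq:schur} we have $\norm{v-g}\lesssim N^8\eta$, and so each component of $v$ is bounded. Now \eqref{eq:res2} and \eqref{eq:par} give $|T_Wg|\lesssim|W|$ in the ring balls. The same bound is clear in the ports.

In the original unit of length, $W$ consists of $N$ resonators of radius $Lr$ and height $O((Lr)^{-2})$, spaced by about $L$, and of the two ports. Since $d\geq3$,
\[ \norm{W}_{L^1}\lesssim N(Lr)^{d-2}+\eta L^{d-2}\lesssim r,\qquad\norm{W}_\KK\lesssim1+\sum_{n=1}^N(r/n)^{d-2}\lesssim1. \]
As $r$ is comparable to a positive power of $\eps$, we obtain (b) and \eqref{eq:link2} for small $c$. To obtain (a) instead, apply lemma \ref{lem:cluster} to $W$ and decrease $c$. \qed

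\section{Correcting layers and proof of theorems \ref{thm:1} and \ref{thm:2}}\label{sect:layers}

Let $R_0<R<R_1$, and let $k$ be a continuous, real and symmetric kernel on $S_R\times S_R$. We use the same letter for a kernel and for its integral operator. The \textit{nonlocal $\delta$-shell} $k$ is described by the equation
\begin{equation}\label{eq:ref}
(\Delta+\lambda)u=(ku)\dd S,
\end{equation}
whose right-hand side is a measure on $S_R$. Its scattering problem is a Fredholm equation in $\mathcal{C}(S_R)$, and it is uniquely solvable. Indeed, a radiating solution of \eqref{eq:ref} has zero energy flux, so it vanishes outside $B_R$ by Rellich's lemma \cite{CK}. Then $ku=0$, and so $u=0$.

\begin{prop}\label{prop:main}
Suppose that $\lambda$ is a Dirichlet eigenvalue of neither $-\Delta$ nor $-\Delta+V_0$ in $B_R$. Then Theorem \ref{thm:1} holds with \eqref{eq:invisible} replaced by the following statement: for $|x|\geq R_1$, $u_{sc}$ is the wave scattered by the nonlocal $\delta$-shell $k$.
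\end{prop}

The Dirichlet eigenvalues are strictly decreasing in $R$, by unique continuation. So the hypothesis holds for all but countably many $R$, as observed in \cite{St}. Theorem \ref{thm:1} is the case $k=0$. Theorem \ref{thm:2} follows from the proposition and the two lemmas of appendix \ref{ap}.

\subsection{The defect of a potential}
Let $0<\kappa<\min(R,R_1-R)$ be small, and let $R\leq\rho\leq R+\kappa$. Then $\lambda$ is not a Dirichlet eigenvalue of $-\Delta$ in $B_\rho$. The Dirichlet Green function of $\Delta+\lambda$ in $B_\rho$ obeys the usual bound
\[ |G(x,y)|\lesssim|x-y|^{2-d}\min\Big(1,\frac{\rho-|y|}{|x-y|}\Big). \]
In particular, $\int_{S_R}|G(x,y)|\dd S(y)\lesssim\kappa^{1/2}$ for all $x$. For small $\kappa$, a Neumann series therefore solves the Dirichlet problem for \eqref{eq:ref} in $B_\rho$. Its Green function $G_*$ and its Poisson kernel $P_*$ satisfy, for $R\leq|y|<\rho$,
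\begin{equation}\label{eq:green}
\begin{gathered}
|G_*(x,y)|\lesssim\min\big(|x-y|^{2-d},\ \kappa^{1/2}|x-y|^{3/2-d}\big),\\
|G_*(x,y)-\Phi(x-y)|\lesssim(\rho-|y|)^{2-d},\qquad|P_*(y,z)|\lesssim(\rho-|y|)^{1-d},
\end{gathered}
\end{equation}
with constants independent of $\rho$ and $\kappa$.

Let $\Lambda^\rho_*$ be the Dirichlet-to-Neumann map on $S_\rho$ of the form
\[ \int_{B_\rho}(\nabla u\cdot\nabla v-\lambda uv)+\int_{S_R}(ku)\,v\dd S. \]
Let $V$ be a bounded real potential with compact support in $B_\rho$. We say that $V$ has \textit{defect} $e$ at radius $\rho$ if its Dirichlet problem in $B_\rho$ is uniquely solvable and its Dirichlet-to-Neumann map is
\[ \Lambda_V^\rho=\Lambda_*^\rho+e,\qquad\text{with }e\in\mathcal C(S_\rho\times S_\rho). \]
The kernel $e$ is then real and symmetric. Since $V_0$ vanishes near $S_R$, the operator $\Lambda^R_{V_0}-\Lambda_0^R$ has a smooth kernel. Thus $V_0$ has a defect $e_0$ at radius $R$, and $e_0$ does not depend on $\kappa$.

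We now compute how the defect changes when links are added. Suppose that $V$ has defect $e$ at radius $\rho$, and let $\rho<\rho'\leq R+\kappa$. Let $W_m\in\mathcal{C}_c^\infty(U_m)$, $1\leq m\leq M$, be regular, where the sets $\overline{U_m}$ are disjoint and lie in $\{\rho<|x|<\rho'\}$. Below, $G_*$ and $P_*$ refer to $B_{\rho'}$.

Let $u$ solve the equation with potential $V+\sum W_m$ in $B_{\rho'}$, and let $u_*$ solve \eqref{eq:ref} with the same boundary values. Replace $u$ inside $B_\rho$ by the solution of the Dirichlet problem for \eqref{eq:ref} with the same trace. By the definition of the defect, the resulting function solves \eqref{eq:ref} with the additional source $(eu)\dd S+\sum W_mu$. Put $g_0=u|_{S_\rho}$ and $g_m=u-\Phi*(W_mu)\in\HH(U_m)$. Then
\begin{equation}\label{eq:rep}
u=u_*+G_*f(g)\quad\text{for }|x|\geq\rho,\qquad f(g)=(eg_0)\dd S+\sum_mT_{W_m}g_m.
\end{equation}
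Hence $g$ solves the system
\begin{equation}\label{eq:system}
g=u_*+\LL g,\qquad(\LL g)_0=G_*f(g),\qquad(\LL g)_m=G_*f(g)-\Phi*(T_{W_m}g_m),
\end{equation}
in $\mathcal C(S_\rho)\times\prod_m\HH(U_m)$, which we endow with the supremum norm. Here $u_*$ stands for the family of its restrictions. Conversely, a solution of \eqref{eq:system} defines $u$ by \eqref{eq:rep} and by the Dirichlet problem for $V$ in $B_\rho$.

If $1-\LL$ is invertible, the new Dirichlet problem is thus uniquely solvable. By Green's formula, $V+\sum W_m$ then has at radius $\rho'$ the defect
\begin{equation}\label{eq:newdefect}
e'(z,z')=\pair{f(g),u_*'},
\end{equation}
where $u_*=P_*(\cdot,z)$, $u_*'=P_*(\cdot,z')$ and $g=(1-\LL)^{-1}u_*$.

\subsection{Construction of the layers}
Given a defect $e$ at radius $\rho$ and a small $s>0$, partition $S_\rho$ into cells $E_i$ of diameter $\lesssim s$, each containing a cap of radius $s$. Enumerate the triples $(i,i',\theta)$, where $\theta=\pm1$, by $m=1,\dots,M$. Note that $M\sim s^{2-2d}$.

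For each triple choose points $x_m\in E_i$ and $y_m\in E_{i'}$. Each cell receives $O(s^{1-d})$ points, so we can arrange that the $2M$ points are at mutual distances $\gtrsim s^2$. Put
\[ h=s^{2d}/3, \]
and move $x_m$ and $y_m$ radially to the sphere of radius $\rho+3mh=\rho+O(s^2)$. Let $\Gamma_m$ be a great circle of that sphere through both points, and let $U_m$ be its $h$-neighbourhood. The sets $U_m$ are at distance at least $h$ from each other and from $S_\rho$. Define
\[ \phi_m=\delta_{x_m}+\theta\delta_{y_m},\qquad t_m=-\frac\theta4\int_{E_i}\int_{E_{i'}}e\dd S\dd S. \]
By polarization,
\[ \sum_{\theta=\pm1}\frac\theta4\big(v(x)+\theta v(y)\big)\big(v'(x)+\theta v'(y)\big)=\frac12\big(v(x)v'(y)+v(y)v'(x)\big). \]
Since $e$ is symmetric, the quantity
\begin{equation}\label{eq:riemann}
\mathcal E(v,v')=\int_{S_\rho}(ev)\,v'\dd S+\sum_mt_m\phi_m(v)\phi_m(v')
\end{equation}
is the error of a Riemann sum. It tends to zero with $s$, uniformly on bounded equicontinuous families, and $|\mathcal E(v,v')|\lesssim s\norm{e}_\infty\norm{v}_{\mathcal C^1}\norm{v'}_{\mathcal C^1}$.

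If $\eps^c\leq h$, proposition \ref{prop:link} provides links $W_m\in\mathcal{C}^\infty_c(U_m)$ for $\phi_m$, of strength $t_m$ and accuracy $\eps$. We call $\sum_mW_m$ a \textit{layer} of mesh $s$ and accuracy $\eps$. The first layer makes the defect small.

\begin{lemma}\label{lem:first}
Let $\kappa$ be sufficiently small, and put $\rho_1=R+\kappa/2$. For every $\eps_1>0$ there are $s$ and $\eps$ with the following property. If a layer for $e_0$ of mesh $s$ and accuracy $\eps$ is added to $V_0$, then the sum has a defect $e_1$ at radius $\rho_1$, and $\norm{e_1}_\infty\leq\eps_1$.
\end{lemma}

\begin{proof}
Let $f^0$ and $\LL^0$ be defined as $f$ and $\LL$, with $T_{W_m}g_m$ replaced by the measure $t_m\phi_m(g_m)\phi_m$. By \eqref{eq:link1}, if $s$ is fixed and $\eps\to0$, then $\LL\to\LL^0$ in norm and the pairing in \eqref{eq:newdefect} converges as well. So it suffices to show that $1-\LL^0$ is invertible for small $s$, and that the corresponding kernel \eqref{eq:newdefect} tends to zero uniformly as $s\to0$.

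Let $Z$ be the set of the $2M$ points. They are separated by $\gtrsim s^2$ and lie within $O(s^2)$ of $S_R$. Hence, for $x\in Z$ and $\varrho>0$,
\begin{equation}\label{eq:frostman}
\sum_{y\in Z,\ 0<|x-y|<\varrho}s^{2d-2}|x-y|^{3/2-d}\lesssim\varrho^{1/2}.
\end{equation}
The same bound holds, for any $x$, for the integral of $|x-y|^{3/2-d}$ over $S_R\cap B(x,\varrho)$. Introduce the seminorm
\[ [g]=\norm{g_0}_{L^1(S_R)}+\max_m\big(|g_m(x_m)|+|g_m(y_m)|\big). \]
As $|t_m|\lesssim s^{2d-2}$, the total variation of $f^0(g)$ is $\lesssim[g]$. Moreover, \eqref{eq:green} and \eqref{eq:frostman} give
\[ [\LL^0g]\lesssim\big(\kappa^{1/2}+s^{2d-2}\kappa^{2-d}\big)[g]. \]
We fix $\kappa$ so that $[\LL^0g]\leq[g]/2$ for all small $s$. If $g=\LL^0g$, then $[g]=0$, so $f^0(g)=0$ and $g=0$. Since $\LL^0$ is compact, $1-\LL^0$ is invertible. The solution of $g=u_*+\LL^0g$ satisfies $[g-u_*]\leq2[\LL^0u_*]$.

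The functions $u_*=P_*(\cdot,z)$, $z\in S_{\rho_1}$, are bounded and equicontinuous near $S_R$, and $\pair{f^0(u_*),v}=\mathcal E(u_*,v)$. Split $G_*$ into a continuous kernel and a kernel supported where $|x-y|<\varrho$. The first contributes $o(1)$ to $[\LL^0u_*]$ as $s\to0$. The second contributes $O(\varrho^{1/2})$, by \eqref{eq:frostman}. The terms in which a link acts on its own points are $O(s^{2d-2})$ for fixed $\kappa$ and $\varrho$. Hence $[\LL^0u_*]\to0$, and
\[ \pair{f^0(g),u_*'}=\mathcal E(u_*,u_*')+O([g-u_*])\to0, \]
uniformly in $z$ and $z'$.
\end{proof}

From now on $\kappa$ is fixed, and constants may depend on it. Once the defect is small, each new layer improves it by a power. Put $\gamma=c/(4d^2)$.

\begin{lemma}\label{lem:step}
Let $\eps$ be sufficiently small, and put $s=\eps^\gamma$ and $\delta=s^{1/(4d)}$. Suppose that $V$ has a defect $e$ at a radius $\rho\in[\rho_1,R+3\kappa/4]$, with $\norm{e}_\infty\leq\eps$. If a layer of mesh $s$ and accuracy $\eps$ is added to $V$, then the sum has a defect $e'$ at radius $\rho+\delta$, and
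\[ \norm{e'}_\infty\leq\eps^{1+\gamma/3}. \]
\end{lemma}

\begin{proof}
For small $\eps$ we have
\begin{equation}\label{eq:sizes}
h^{2d}\sim\eps^c,\qquad M\leq h^{-1},\qquad|t_m|\leq\eps.
\end{equation}
In particular $\eps^c\leq h$, so the layer is defined. The sets $U_m$ lie in $B_{\rho+\delta/2}$, and by \eqref{eq:link1} each form $\pair{T_{W_m}\cdot,\cdot}$ has norm $O(\eps)$.

From \eqref{eq:green} and the separation of the sets $U_m$ we obtain
\[ \norm{\LL}\lesssim\eps Mh^{2-d}\leq\eps h^{1-d}\ll1. \]
So $1-\LL$ is invertible, and $\norm{g-u_*}\lesssim\eps h^{1-d}\norm{u_*}$. By \eqref{eq:green} and interior estimates, the functions $u_*$ and $u_*'$ in \eqref{eq:newdefect} have $\mathcal C^1$ norm $O(\delta^{-d})$ on $\{\rho\leq|x|\leq\rho+\delta/2\}$.

In \eqref{eq:newdefect} we first replace $g$ by $u_*$, then apply \eqref{eq:link1} to each link, and finally estimate \eqref{eq:riemann}. These three steps give
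\[ |e'(z,z')|\lesssim\delta^{-2d}\big(\eps^2h^{-d}+\eps^{1+c}h^{-1}+\eps s\big)\lesssim\eps s^{1/2}=\eps^{1+\gamma/2}. \]
The lemma follows.
\end{proof}

\subsection{Proof of proposition \ref{prop:main}}
Take $\eps_1$ small and define $\eps_{j+1}=\eps_j^{1+\gamma/3}$. Let $s_j$, $\delta_j$ and $h_j$ be the corresponding parameters in lemma \ref{lem:step}, and put $\rho_{j+1}=\rho_j+\delta_j$. If $\eps_1$ is small, then $\rho_j$ increases to a limit $\rho_\infty<R+3\kappa/4$.

Lemma \ref{lem:first} gives a potential $V_1$, and lemma \ref{lem:step} gives $V_{j+1}$ from $V_j$. Each $V_j$ has a defect $e_j$ at radius $\rho_j$, with $\norm{e_j}_\infty\leq\eps_j$. We use links of type (a) throughout, or links of type (b) throughout. In case (a) the links are chosen one at a time, and the size of each cluster is taken smaller than the radii of all earlier wells.

Let $W$ be the sum of all the layers, and put $V=V_0+W$. The sum is locally finite off $S_{\rho_\infty}$, so $W$ is smooth there. We now let $m$ run over all the links added to $V_1$, and we write $\eps(m)$ and $h(m)$ for the parameters of the layer containing $W_m$. The distance between two different sets $U_m$ and $U_n$ is at least $\max(h(m),h(n))$. By \eqref{eq:sizes},
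\begin{equation}\label{eq:sum}
\sum_m\eps(m)^c\,h(m)^{4-2d}\lesssim\sum_jh_j^3,
\end{equation}
and the right-hand side tends to zero with $\eps_1$.

\smallskip
\textit{The size of the potential.} In case (a), $W$ is a sum of non-positive wells with disjoint supports. Their radii satisfy $r_{n+1}\leq r_n/2$, and their depths are at most $C_dr_n^{-2}$. Therefore, for all $a>0$ and $p<d/2$,
\[ |\{|W|>a\}|\lesssim\sum_{r_n^2<C_d/a}r_n^d\lesssim a^{-d/2},\qquad\norm{W}_{L^p}^p\lesssim\sum_nr_n^{d-2p}\lesssim r_1^{d-2p}. \]
Since $r_1$ is at our disposal, this proves condition (a) of Theorem \ref{thm:1}.

In case (b), a given point lies at distance less than $h(m)/2$ from $U_m$ for at most one $m$. That link contributes at most $C$ to the Kato integral at the point. The others contribute $\lesssim\sum_m\eps(m)^ch(m)^{2-d}$. Since $V_1$ is bounded, \eqref{eq:sum} gives $\norm{W}_\KK<\infty$. In both cases $W\in L^1$.

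\smallskip
\textit{The Dirichlet problem.} Let $\rho'=R+\kappa$, and let $u_*$ solve \eqref{eq:ref} in $B_{\rho'}$ with smooth boundary values. Consider the system \eqref{eq:system} for the potential $V_1$, the defect $e_1$ and all the links $W_m$, in the space of bounded sequences $g$. By \eqref{eq:link2}, \eqref{eq:green} and \eqref{eq:sum},
\[ \norm{\LL}\lesssim\eps_1+\sum_m\eps(m)^ch(m)^{2-d}, \]
so $\norm{\LL}\leq1/2$ if $\eps_1$ is small. The system therefore has a unique bounded solution. By \eqref{eq:link2}, $f(g)$ is a finite measure. Hence \eqref{eq:rep} yields a solution $u$ of $(\Delta+\lambda-V)u=0$ in $B_{\rho'}$, with the boundary values of $u_*$ and with $\norm{Vu}_{L^1}\lesssim\norm{u_*}_{L^\infty}$.

Conversely, let $u$ be any distributional solution with $Vu\in L^1$ and these boundary values. It is continuous and locally $H^1$ off $S_{\rho_\infty}$, where $V$ is locally bounded. The derivation of \eqref{eq:rep} and \eqref{eq:system} applies to it, since the source is a finite measure. This gives $\norm{g_m}\lesssim h(m)^{2-d}$, and then
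\[ \norm{T_{W_m}g_m}_{L^1}\lesssim\eps(m)^ch(m)^{2-d} \]
by \eqref{eq:link2}. Inserting this in \eqref{eq:system} and using \eqref{eq:sum}, we see that $g$ is bounded. So $u$ is the solution constructed above.

Let $u_j$ be the solution for $V_j$ with the same boundary values. It is obtained by dropping the later layers from $\LL$. The truncated operators converge to $\LL$ in norm, so $u_j\to u$ pointwise in $\{\rho_\infty<|x|<\rho'\}$. On the other hand, \eqref{eq:rep} applied to $V_j$, with no links, reads
\[ u_j=u_*+G_*\big((e_ju_j)\dd S\big)\qquad\text{for }|x|\geq\rho_j. \]
Hence $u_j=u_*+O(\eps_j)$ on that set. We conclude that
\begin{equation}\label{eq:same}
u=u_*\qquad\text{in }\{\rho_\infty<|x|<\rho'\}.
\end{equation}
By linearity, all this holds for complex boundary values too.

\smallskip
\textit{The scattering problem.} Given an incident wave, let $u_*$ be the total wave of the nonlocal $\delta$-shell $k$. Replace it inside $B_{\rho'}$ by the solution $u$ above. By \eqref{eq:same}, the result is a total wave for $V$. It has the required values outside $B_{\rho'}$, and it satisfies the required $L^1$ bound.

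Conversely, take any total wave for $V$ and replace it inside $B_{\rho'}$ by the solution of \eqref{eq:ref} with the same boundary values. By \eqref{eq:same}, we obtain a total wave for $k$, which is unique. Together with uniqueness for the Dirichlet problem, this proves uniqueness for \eqref{eq:S}.

Finally, in case (b) we have $|T_{W_m}g_m|\lesssim|W_m|$ uniformly in $m$. So $F=Vu_{to}$ satisfies $|F|\lesssim|V|$, and $u_{sc}=\Phi_\lambda*F$ is bounded. Also
\[ \norm{F}_{\dot H^{-1}}^2\lesssim\iint\frac{|F(x)|\,|F(y)|}{|x-y|^{d-2}}\dd x\dd y\lesssim\norm{V}_{L^1}\norm{V}_\KK, \]
so that $u_{sc}\in H^1_{\rm loc}(\Rd)$. \qed

\appendix

\section{Admissible kernels and nonlocal $\delta$-shells}\label{ap}

This appendix contains the two lemmas that reduce Theorem \ref{thm:2} to proposition \ref{prop:main}. We use the standard properties of layer potentials, for which we refer to \cite{CK}. The first lemma is the converse part of the theorem.

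\begin{lemma}
Let $V$ be a real potential whose scattered waves belong to $L^\infty\cap H^1_{\rm loc}$. Then $u_{sc}(x,y)$ satisfies conditions {\rm(i)--(iii)} with $R_1$ in place of $R_0$.
\end{lemma}

\begin{proof}
Condition (i) is part of \eqref{eq:S}. Let $u$ and $v$ be two total waves. Away from the sources they are locally bounded $H^1$ functions with integrable Laplacians. By mollification, the vector field $u\nabla v-v\nabla u$ is divergence free there. Green's formula and the radiation condition then give (ii). Since $V$ is real, the same argument applies to $\overline u$ and $v$ in $B_\rho$, and it gives (iii).
\end{proof}

\begin{lemma}
Let $A$ be an admissible kernel. For all but countably many $R>R_0$ there is a smooth, real and symmetric kernel $k$ on $S_R\times S_R$ whose near-field data equal $A(x,y)$ for $|x|,|y|>R$.
\end{lemma}

\begin{proof}
Discard the radii for which $\lambda$ is a Dirichlet eigenvalue of $-\Delta$ in $B_R$. The single layer operator $\SL_0$ on $S_R$, with kernel $\Phi_\lambda(x-y)$, is then an isomorphism from $H^{-1/2}$ to $H^{1/2}$. So $\SL=\SL_0+A$ is Fredholm of index zero, and its kernel consists of smooth functions.

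We first show that $\SL$ is injective for all but countably many $R$. Suppose that $\SL\varphi_R=0$. Regard $\varphi_R$ as a function on the unit sphere, normalized in $L^2$, and put
\[ w_R=\int_{S_R}u_y\,\varphi_R(y)\dd S(y). \]
This function vanishes for $|x|\geq R$, by uniqueness for the exterior Dirichlet problem. It solves the Helmholtz equation in $\{R_0<|x|<R\}$, and its normal derivative on $S_R$ from the inside is $-\varphi_R$.

Let $R<R'$ be two such radii. We integrate (iii) against $\overline{\varphi_R(y)}\varphi_{R'}(z)$ and let $\rho$ increase to $R$. This gives
\begin{equation}\label{eq:orth}
\int_{S_R}w_{R'}\,\overline{\varphi_R}\dd S=0.
\end{equation}
If there were uncountably many such radii, the set of pairs $(R,\varphi_R)$ would have a non-isolated point in the separable space $\R\times\mathcal C^1(S_1)$. Near that point, the functions $w_{R'}$ are uniformly $\mathcal C^{1,1/2}$ up to $S_{R'}$ from the inside. Hence $w_{R'}=(R'-R)(\varphi_{R'}+o(1))$ on $S_R$. Dividing \eqref{eq:orth} by $R'-R$ and passing to the limit contradicts the normalization.

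Now let $\SL$ be invertible, and define
\[ k=\SL_0^{-1}-\SL^{-1}=\SL_0^{-1}A\SL_0^{-1}-\SL_0^{-1}A\SL^{-1}A\SL_0^{-1}. \]
This operator has a smooth symmetric kernel, and $\SL_0k\SL=A$. For $|y|>R$, let $p_y$ be the exterior Poisson kernel, so that $v(y)=\int_{S_R}v\,p_y\dd S$ for every radiating solution $v$ outside $B_R$. By (i) and (ii), on $S_R$ we have
\[ \Phi_\lambda(\cdot-y)=\SL_0p_y,\qquad A(\cdot,y)=Ap_y,\qquad u_y=\SL p_y. \]
It follows that $A(\cdot,y)=\SL_0ku_y$ on $S_R$. Thus $A(\cdot,y)=\Phi_\lambda*((ku_y)\dd S)$ outside $B_R$, which means that $A(\cdot,y)$ is the wave scattered by $k$.

It remains to see that $k$ is real. By Green's formula for \eqref{eq:ref}, condition (iii) says that
\[ \int_{S_R}\big(\overline{u_y}\,ku_z-u_z\,\overline{ku_y}\big)\dd S=0\qquad\text{for }|y|,|z|>R. \]
The traces of the functions $u_y$ span a dense subspace of $L^2(S_R)$. Indeed, if $\int_{S_R} u_y\varphi\dd S=0$ for all $|y|>R$, then letting $y$ approach $S_R$ gives $\SL\varphi=0$. Therefore $k$ is Hermitian. As it is also symmetric, it is real.
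\end{proof}

\end{document}
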